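\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\dd}{\mathrm d}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\PP}{\mathcal P}
\newcommand{\bmu}{\boldsymbol\mu}
\newcommand{\id}{\mathrm{id}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title{Complex atoms and the linear inequalities of free entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}\noindent
We determine the linear inequalities that hold between the free entropies of linear combinations of free self-adjoint random variables. Up to an additive constant, they are exactly those satisfied by the free entropy dimension of finitely supported laws, which is an explicit piecewise quadratic function of the masses. No constant is needed when all coefficients equal one. Along the free central limit theorem we obtain the complete list, with sharp constants: the entropy gap to the semicircle law is decreasing and convex, its second derivative is decreasing, and it obeys no further linear inequality. As applications, we prove that free entropy is jointly concave in the convolution exponents and satisfies a H\"older inequality, and that sums and differences have the same free entropy up to a universal constant. We also show that concavity fails for triples of variables.
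\end{abstract}

\section{Introduction and main results}

The differential entropy $h$ of sums of independent random variables satisfies many linear inequalities. The best known one, due to Artstein, Ball, Barthe and Naor~\cite{ABBN}, says that $h(S_n/\sqrt n)$ increases with $n$ when $S_n$ is a sum of $n$ i.i.d.\ terms. Others are the concavity of $n\mapsto h(S_n)$ and the entropic sumset inequalities (see~\cite{KM}). Makkuva and Wu~\cite{MW} proved that, for linear combinations with integer coefficients, the balanced inequalities of this kind are the same for differential and for discrete entropy. The discrete problem belongs to additive combinatorics, and no description of all its solutions is known.

In this paper we show that the corresponding problem in free probability has an explicit answer. We begin with some notation.

Let $\PP$ be the set of compactly supported probability measures on $\RR$, that is, of laws of bounded self-adjoint elements of a tracial probability space. We write $\boxplus$ for free convolution, $\mu^{\boxplus t}$ for the free convolution power of real exponent $t\ge1$ (see~\cite{NS}), $\lambda_*\mu$ for the dilation of $\mu$ by $\lambda$, and $\gamma_v$ for the centered semicircle law of variance $v$. Voiculescu's \emph{free entropy} and \emph{free entropy dimension} \cite{V93,V94} are
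\[
\chi(\mu):=\iint\log|a-b|\,\mu(\dd a)\mu(\dd b)+\frac34+\frac12\log(2\pi),
\qquad
\delta(\mu):=1-\sum_{a\in\RR}\mu(\{a\})^2 .
\]
We put $\PP_0:=\{\mu\in\PP:\chi(\mu)>-\infty\}$, and we write $\chi(x)$ for the free entropy of the law of an element $x$.

By a \emph{linear form} in $\bmu=(\mu_1,\dots,\mu_n)$ we mean an expression
\[
L(\bmu)={\lambda_1}_*\,\mu_{i_1}^{\boxplus t_1}\boxplus\cdots\boxplus{\lambda_r}_*\,\mu_{i_r}^{\boxplus t_r},
\]
with $r\ge1$, real coefficients $\lambda_l\ne0$, exponents $t_l\ge1$, and indices $i_l$ that may repeat. When all exponents equal $1$, this is the law of $\sum_l\lambda_ly_l$, where the $y_l$ are free and $y_l$ has law $\mu_{i_l}$.

The atoms of $L(\bmu)$ are known. By~\cite{BV98}, those of $\mu\boxplus\nu$ are the points $a+b$ for which $\mu(\{a\})+\nu(\{b\})-1$ is positive, and this number is their mass. By~\cite{BB04}, those of $\mu^{\boxplus t}$ are the points $ta$ for which $1-t(1-\mu(\{a\}))$ is positive, and again this number is their mass. Hence
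\begin{equation}\label{eq:dimension}
1-\delta\bigl(L(\bmu)\bigr)=\sum_{a_1,\dots,a_r}\Bigl(1-\sum_{l=1}^rt_l\bigl(1-\mu_{i_l}(\{a_l\})\bigr)\Bigr)_+^2,
\end{equation}
where $a_l$ ranges over the atoms of $\mu_{i_l}$. Our first main result is the following.

\begin{theorem}\label{thm:transfer}
Let $L_1,\dots,L_k$ be linear forms and let $c_1,\dots,c_k$ be real numbers with $\sum_jc_j=0$. The following statements are equivalent:
\begin{itemize}
\item[(i)] $\sum_jc_j\,\chi(L_j(\bmu))$ is bounded from below on $\PP_0^n$;
\item[(ii)] $\sum_jc_j\,\delta(L_j(\bmu))\ge0$ whenever $\mu_1,\dots,\mu_n$ are finitely supported.
\end{itemize}
If all the coefficients of all the forms equal $1$, they are also equivalent to:
\begin{itemize}
\item[(iii)] $\sum_jc_j\,\chi(L_j(\bmu))\ge0$ on $\PP_0^n$.
\end{itemize}
\end{theorem}

The condition $\sum_jc_j=0$ is necessary for (i), as one sees by dilating all the laws. By~\eqref{eq:dimension}, statement (ii) is an elementary inequality on probability vectors. It involves neither the positions of the atoms nor the coefficients $\lambda_l$, so the arithmetic that makes the classical problem hard disappears.

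The proof, given in Section~\ref{sec:proof}, rests on one observation. For each $\zeta$ in the upper half-plane, the points where the Cauchy transform of $\mu$ equals $1/\zeta$ carry natural masses, which behave under $\boxplus$ exactly like atoms. The free entropy is an integral over $\zeta$ of the entropy dimension of these \emph{complex atoms}. The tools are subordination \cite{V93,Biane98,BB07} and the Littlewood--Paley identity combined with a Nevanlinna counting function, as in the theory of composition operators~\cite{Shapiro}.

Theorem~\ref{thm:transfer} does not provide the optimal additive constant in general. We can find it for the inequalities that concern the free central limit theorem. For $\mu\in\PP_0$ with variance $\sigma^2$, let
\[
D_\mu(t):=\chi(\gamma_{\sigma^2})-\chi\bigl({t^{-1/2}}_*\,\mu^{\boxplus t}\bigr)=\frac12\log(2\pi\mathrm e\,t\sigma^2)-\chi(\mu^{\boxplus t}),\qquad t\ge1 .
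\]
Shlyakhtenko~\cite{Shl} solved the free version of Shannon's problem by proving that $D_\mu$ is non-increasing along the integers. Dadoun and Youssef~\cite{DY} derived this from a maximal correlation inequality. Shlyakhtenko and Tao~\cite{ST} extended it to real $t$, and Garza-Vargas, Srivastava and Stier~\cite{GSS} recently recovered that extension from inequalities for real-rooted polynomials. Higher-order monotonicity has been discussed for classical limit theorems (see~\cite{Yu}), but as far as we know even the convexity of $D_\mu$ had not been established. Our second main result shows that monotonicity persists for exactly two more orders.

\begin{theorem}\label{thm:clt}
For every $\mu\in\PP_0$ there is a measurable $w_\mu\colon(1,\infty)\to[0,\infty]$, everywhere positive unless $\mu$ is semicircular, such that
\begin{equation}\label{eq:clt}
D_\mu(t)=\int_t^\infty\Bigl(1-\frac tr\Bigr)^2w_\mu(r)\,\dd r,\qquad t\ge1 .
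\end{equation}
In particular, unless $\mu$ is semicircular, $D_\mu$ is strictly decreasing and strictly convex, and $D_\mu''$ is strictly decreasing on $(1,\infty)$.

Moreover, given $t_1,\dots,t_k\ge1$ and real numbers $c_1,\dots,c_k$, the inequality $\sum_jc_jD_\mu(t_j)\ge0$ holds for all $\mu\in\PP_0$ if and only if
\begin{equation}\label{eq:criterion}
\sum_jc_j(1-st_j)_+^2\ge0\qquad\text{for all }s\in(0,1).
\end{equation}
If \eqref{eq:criterion} fails, then $\sum_jc_jD_\mu(t_j)$ is unbounded from below on $\PP_0$.
\end{theorem}

Thus, writing $D_n:=D_\mu(n)$, we always have
\[
D_n-2D_{n+1}+D_{n+2}\ge0,\qquad D_n-3D_{n+1}+3D_{n+2}-D_{n+3}\ge0,
\]
whereas $D_1-4D_2+6D_3-4D_4+D_5$ can be arbitrarily negative (take $s=1/4$). By Williamson's theorem~\cite{Will}, the functions $t\mapsto(1-st)_+^2$ generate the closed cone of functions $f$ with $f\ge0$, $f'\le0$, $f''\ge0$ and $f'''\le0$ in the sense of distributions. So every linear inequality satisfied by all the $D_\mu$ follows from these four sign conditions. Theorem~\ref{thm:clt} is proved in Section~\ref{sec:clt}, where $w_\mu$ is given explicitly.

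For summands with different laws, we obtain the following new inequalities in Section~\ref{sec:concavity}. Here $\Phi(\mu):=\frac{4\pi^2}3\int f^3$ is the \emph{free Fisher information} of a law with density $f$, and $\Phi(\mu):=\infty$ if there is no density.

\begin{corollary}\label{cor:concavity}
Let $n\ge2$.
\begin{itemize}
\item[(i)] For $\mu_1,\dots,\mu_n\in\PP_0$, the free entropy of $\mu_1^{\boxplus t_1}\boxplus\cdots\boxplus\mu_n^{\boxplus t_n}$ is a concave function of $(t_1,\dots,t_n)\in[1,\infty)^n$, and its free Fisher information is a convex function.
\item[(ii)] Let $t_1,\dots,t_n>1$ satisfy $\sum_i1/t_i=1$. The inequality
\[
\chi(\mu_1\boxplus\cdots\boxplus\mu_n)\ge\sum_{i=1}^n\frac1{t_i}\,\chi\bigl(\mu_i^{\boxplus t_i}\bigr)
\]
holds on $\PP_0^n$ if and only if $t_i\ge2$ for all $i$.
\item[(iii)] If $x$ and $y$ are free and have finite free entropy, then $|\chi(x+y)-\chi(x-y)|\le4$. If they have the same law, then moreover $\chi(x+y)\le\chi(x-y)$.
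\end{itemize}
\end{corollary}

Since $\chi(\mu^{\boxplus t})\ge\chi(\mu)+\frac12\log t$, the H\"older inequality (ii) strengthens the free entropy power inequality of Szarek and Voiculescu~\cite{SV} whenever no summand carries more than half of $\sum_i\mathrm e^{2\chi(\mu_i)}$. Both assertions of (iii) are false in classical probability (see \cite{LP,ALM}).

The monotonicity proofs of \cite{DY,ST} apply to tuples, with Voiculescu's non-microstates entropy $\chi^*$. Our results are confined to one variable, and Section~\ref{sec:multi} shows that this is not an artifact of the method.

\begin{proposition}\label{pro:multi}
There is a triple $x$ of bounded self-adjoint elements with $\chi^*(x)>-\infty$ such that, if $s_k$ is the sum of $k$ free copies of $x$, then
\[
7\chi^*(s_4)<4\chi^*(s_1)+3\chi^*(s_8).
\]
Hence neither $k\mapsto\chi^*(s_k)$ nor $k\mapsto\chi^*(s_k/\sqrt k)$ is concave.
\end{proposition}

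\section{Proof of Theorem~\ref{thm:transfer}}\label{sec:proof}

Let $\CC^+$ be the open upper half-plane and $\dd A$ the area measure. For $\mu\in\PP$, set
\[
G_\mu(z):=\int\frac{\mu(\dd x)}{z-x},\qquad F_\mu:=\frac1{G_\mu},\qquad\eta_\mu:=F_\mu-\id .
\]
Then $\eta_\mu(z)=b+\int(x-z)^{-1}\rho(\dd x)$ for a real number $b$ and a compactly supported measure $\rho$ whose mass is the variance of $\mu$. In particular, $\im\eta_\mu\ge0$ on $\CC^+$.

We use subordination in the following form. For $\mu,\nu\in\PP$ and $t>1$, there are analytic self-maps $\omega,\tilde\omega,\omega_t$ of $\CC^+$ such that
\begin{align}
F_{\mu\boxplus\nu}&=F_\mu\circ\omega=F_\nu\circ\tilde\omega=\omega+\tilde\omega-\id,\label{eq:sub}\\
F_{\mu^{\boxplus t}}&=F_\mu\circ\omega_t=\frac{t\,\omega_t-\id}{t-1};\label{eq:subt}
\end{align}
see \cite{Biane98,BB07} and \cite{BB04}. Moreover, $\omega_t$ extends to a continuous self-map of $\CC^+\cup\RR$; see \cite{BB05,Huang}.

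A \emph{mass family} is an at most countable, possibly empty, family $p=(p_k)$ of positive numbers with sum at most $1$, considered up to reindexing. We put $|p|_1:=\sum p_k$ and $|p|_2^2:=\sum p_k^2$. Imitating the rules for atoms, we let $p\boxplus q$ consist of the positive numbers among the $p_k+q_l-1$, and $p^{\boxplus t}$ of the positive numbers among the $1-t(1-p_k)$. These are mass families, because
\begin{equation}\label{eq:dominated}
p_k+q_l-1\le p_kq_l\qquad\text{and}\qquad1-t(1-p_k)\le p_k .
\end{equation}
For $\zeta\in\CC^+$, we define the family of masses of the complex atoms of $\mu$ at $\zeta$ by
\[
A_\mu(\zeta):=\Bigl(\frac{\im z}{\im\zeta}\ :\ z\in\CC^+,\ F_\mu(z)=\zeta\Bigr),
\]
and we set $A_\mu(\bar\zeta):=A_\mu(\zeta)$. For example, $F_{\gamma_v}$ is inverted by $\zeta\mapsto\zeta+v/\zeta$. So $A_{\gamma_v}(\zeta)$ consists of the single number $1-v/|\zeta|^2$ if this number is positive, and it is empty otherwise.

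\begin{lemma}\label{lem:atoms}
Let $\mu,\nu\in\PP$, $t\ge1$, $\lambda\ne0$ and $\zeta\in\CC^+$. Then $A_\mu(\zeta)$ is a mass family, and
\[
A_{\mu\boxplus\nu}(\zeta)=A_\mu(\zeta)\boxplus A_\nu(\zeta),\qquad
A_{\mu^{\boxplus t}}(\zeta)=A_\mu(\zeta)^{\boxplus t},\qquad
A_{\lambda_*\mu}(\zeta)=A_\mu(\zeta/\lambda).
\]
\end{lemma}

\begin{proof}
The first assertion is Littlewood's inequality. Let $z_1,\dots,z_k$ be distinct preimages of $\zeta$. The function $(F_\mu-\zeta)/(F_\mu-\bar\zeta)$ is bounded by $1$ and vanishes at the $z_j$, so
\[
\log\Bigl|\frac{F_\mu(iy)-\bar\zeta}{F_\mu(iy)-\zeta}\Bigr|\ge\sum_j\log\Bigl|\frac{iy-\bar z_j}{iy-z_j}\Bigr|,\qquad y>0 .
\]
Multiply by $y/2$ and let $y\to\infty$. Since $F_\mu(iy)=iy+O(1)$, we get $\im\zeta\ge\sum_j\im z_j$.

If $F_{\mu\boxplus\nu}(z)=\zeta$, then by \eqref{eq:sub} the points $z_1=\omega(z)$ and $z_2=\tilde\omega(z)$ satisfy
\begin{equation}\label{eq:pair}
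F_\mu(z_1)=F_\nu(z_2)=\zeta,\qquad z=z_1+z_2-\zeta .
\end{equation}
Conversely, suppose that $z,z_1,z_2\in\CC^+$ satisfy \eqref{eq:pair}. Then $z_2=z+\eta_\mu(z_1)$ and $z_1=z+\eta_\nu(z_2)$. So $z_1$ is a fixed point of
\[
w\longmapsto z+\eta_\nu\bigl(z+\eta_\mu(w)\bigr),
\]
and so is $\omega(z)$. This analytic self-map of $\CC^+$ takes values in $\{\im w\ge\im z\}$, so it is not the identity. By Schwarz's lemma it has at most one fixed point. Hence $z_1=\omega(z)$, $z_2=\tilde\omega(z)$ and $F_{\mu\boxplus\nu}(z)=\zeta$. The preimages of $\zeta$ under $F_{\mu\boxplus\nu}$ are therefore in bijection with the pairs of preimages $(z_1,z_2)$ such that $z_1+z_2-\zeta\in\CC^+$. Taking imaginary parts gives the first rule.

The second rule is obtained in the same way from \eqref{eq:subt}. Indeed, if $F_\mu(z_1)=\zeta$ and $z=tz_1-(t-1)\zeta$ lies in $\CC^+$, then both $z_1$ and $\omega_t(z)$ are fixed by $w\mapsto z+(t-1)\eta_\mu(w)$, so they coincide. The third rule follows from $F_{\lambda_*\mu}(z)=\lambda F_\mu(z/\lambda)$.
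\end{proof}

We now introduce the dilation-invariant measure on $\CC^+$ given by
\[
m(\dd\zeta):=\frac2\pi\,\frac{(\im\zeta)^2}{|\zeta|^4}\,\dd A(\zeta)=\frac2\pi\sin^2\theta\,\dd\theta\,\frac{\dd r}r,\qquad\zeta=r\mathrm e^{i\theta}.
\]
Note that $m(\{1<|\zeta|<R\})=\log R$. For every measurable $f\ge0$, the area formula gives
\begin{equation}\label{eq:area}
\int\sum_{F_\mu(z)=\zeta}f(z)\,m(\dd\zeta)=\frac2\pi\int_{\CC^+}f\,\frac{(\im F_\mu)^2}{|F_\mu|^4}\,|F_\mu'|^2\,\dd A .
\end{equation}
The next formula is the heart of the paper.

\begin{proposition}\label{pro:formula}
For every $\mu\in\PP$,
\[
\chi(\mu)=\frac12\log(2\pi\mathrm e)-\frac34+\lim_{R\to\infty}\Bigl(\log R-\int_{|\zeta|<R}|A_\mu(\zeta)|_2^2\,m(\dd\zeta)\Bigr).
\]
\end{proposition}

\begin{proof}
Let $J_\mu(R)$ denote the last integral, and put $e_\mu(z):=\frac2\pi(\im z)^2|G_\mu'(z)|^2$. By \eqref{eq:area},
\[
J_\mu(R)=\int_{\{|F_\mu|<R\}}e_\mu\,\dd A .
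\]
For $\gamma=\gamma_1$ we have $\chi(\gamma)=\frac12\log(2\pi\mathrm e)$ and
\[
J_\gamma(R)=\int_1^R(1-r^{-2})^2\,\frac{\dd r}r=\log R-\frac34+o(1).
\]
It therefore suffices to prove that $J_\gamma(R)-J_\mu(R)\to\chi(\mu)-\chi(\gamma)$.

The function $e_\gamma$ is bounded, since $\im z\,|G_\gamma'(z)|\le|G_\gamma(z)|\le1$. Outside a fixed half-disc, the functions $F_\mu-\id$ and $F_\gamma-\id$ are bounded, $e_\mu$ and $e_\gamma$ are $O(|z|^{-2})$, and $e_\gamma-e_\mu=O(|z|^{-3})$. In that region, replacing the conditions $|F_\mu|<R$ and $|F_\gamma|<R$ by $|z|<R$ changes the integrals by $O(1/R)$. Inside the half-disc we use monotone convergence. Altogether,
\[
J_\gamma(R)-J_\mu(R)\longrightarrow I:=\int_{\CC^+}(e_\gamma-e_\mu)\,\dd A\in[-\infty,\infty).
\]

Let $\hat\mu(k):=\int\mathrm e^{-ikx}\mu(\dd x)$. Then $G_\mu'(z)=\int_0^\infty k\,\mathrm e^{ikz}\hat\mu(k)\,\dd k$, and Plancherel's theorem yields
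\[
\int_\RR e_\mu(x+iy)\,\dd x=4y^2\int_0^\infty k^2\mathrm e^{-2ky}|\hat\mu(k)|^2\,\dd k .
\]
Integrating in $y$, we find
\[
I=\int_0^\infty\bigl(|\hat\gamma(k)|^2-|\hat\mu(k)|^2\bigr)\frac{\dd k}k .
\]
The exchange of integrals is allowed because the positive part of this last integrand is integrable. Finally, we integrate the identity
\[
\int_0^\infty\bigl(\mathrm e^{-k}-\mathrm e^{-\varepsilon k}\cos k(a-b)\bigr)\frac{\dd k}k=\frac12\log\bigl(\varepsilon^2+(a-b)^2\bigr)
\]
against $\mu\otimes\mu$ and let $\varepsilon\downarrow0$. By monotone convergence,
\[
\iint\log|a-b|\,\mu(\dd a)\mu(\dd b)=\int_0^\infty\bigl(\mathrm e^{-k}-|\hat\mu(k)|^2\bigr)\frac{\dd k}k .
\]
The same holds for $\gamma$, so $I=\chi(\mu)-\chi(\gamma)$.
\end{proof}

By \eqref{eq:dominated}, Lemma~\ref{lem:atoms} and Proposition~\ref{pro:formula}, both $\chi(\mu\boxplus\nu)$ and $\chi(\mu^{\boxplus t})$ are at least $\chi(\mu)$. Hence linear forms map $\PP_0^n$ to $\PP_0$. Also, the function $\mathbf 1_{|\zeta|>1}-|A_\mu(\zeta)|_2^2$ has constant sign on each side of the unit circle, so it is $m$-integrable when $\mu\in\PP_0$. We thus have the absolutely convergent formula
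\begin{equation}\label{eq:difference}
\chi(\mu)-\chi(\nu)=\int\bigl(|A_\nu(\zeta)|_2^2-|A_\mu(\zeta)|_2^2\bigr)\,m(\dd\zeta),\qquad\mu,\nu\in\PP_0 .
\end{equation}

This is all we need for forms with unit coefficients. To treat general coefficients, we use the boundary behavior of convolution powers. The next lemma is known \cite{BB04,BB05,Huang}; we give the argument because Section~\ref{sec:clt} relies on it. When $\mu$ is fixed, we abbreviate $F_t:=F_{\mu^{\boxplus t}}$ and set
\[
g(z):=\int\frac{\rho(\dd x)}{|x-z|^2}=\frac{\im\eta_\mu(z)}{\im z},\qquad H_t:=\id-(t-1)\eta_\mu .
\]

\begin{lemma}\label{lem:boundary}
Let $\mu\in\PP$ have no atom and let $t>1$. Then $F_t$ extends to a continuous function without zeros on $\CC^+\cup\RR$. It is analytic near every point of the bounded open set $U_t:=\{\xi\in\RR:\im F_t(\xi)>0\}$, and $\mu^{\boxplus t}$ has density $\im F_t/(\pi|F_t|^2)$.
\end{lemma}

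\begin{proof}
Continuity follows from \eqref{eq:subt}. The proof of Lemma~\ref{lem:atoms} shows that $\omega_t$ is a bijection from $\CC^+$ onto
\[
\Omega_t:=\{z\in\CC^+:\im H_t(z)>0\}=\{z\in\CC^+:(t-1)g(z)<1\},
\]
with inverse $H_t$. If $\xi\in U_t$, then $z:=\omega_t(\xi)$ lies in $\CC^+$ and $H_t(z)=\xi$. So $(t-1)g(z)=1$, and
\begin{equation}\label{eq:nonzero}
\re H_t'(z)=(t-1)\int\bigl(|x-z|^{-2}-\re(x-z)^{-2}\bigr)\rho(\dd x)>0 .
\end{equation}
The local inverse of $H_t$ therefore continues $\omega_t$, and hence $F_t$, analytically across $\xi$.

Suppose that $F_t(\xi)=0$ for some real $\xi$. Then $x_0:=\omega_t(\xi)$ is real. Fatou's lemma gives $(t-1)\int|x-x_0|^{-2}\rho(\dd x)\le1$, so $x_0+iy\in\Omega_t$ for all $y>0$. For $z,z'\in\Omega_t$, the Cauchy--Schwarz inequality gives
\[
|F_\mu(z)-F_\mu(z')|\le\bigl(1+\sqrt{g(z)g(z')}\bigr)|z-z'|\le\frac t{t-1}|z-z'| .
\]
Take $z=x_0+iy$ and $z'=\omega_t(\xi+i\varepsilon)$, and let $\varepsilon\downarrow0$. We get $|F_\mu(x_0+iy)|\le ty/(t-1)$. Then $\mu(\{x_0\})=\lim_{y\downarrow0}y|G_\mu(x_0+iy)|>0$, a contradiction. So $1/F_t$ is continuous up to the real line, and Stieltjes inversion gives the density.
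\end{proof}

\begin{proposition}\label{pro:dilation}
For every $\lambda\ne0$ there is a finite constant $C_\lambda$, with $C_{-1}=2$, such that
\[
\bigl|\chi(\lambda_*\mu\boxplus\nu)-\chi(\mu\boxplus\nu)\bigr|\le2C_\lambda\qquad\text{for all }\mu\in\PP_0,\ \nu\in\PP .
\]
\end{proposition}

\begin{proof}
For $t>1$ let $n_t(\zeta):=|A_\mu(\zeta)^{\boxplus t}|_1=|A_{\mu^{\boxplus t}}(\zeta)|_1$. We first represent $1-n_t$ as a potential. By Lemma~\ref{lem:boundary}, almost every $\zeta\in\CC^+$ is neither in $F_t(\RR)$ nor a critical value of $F_t$. For such a $\zeta$, the function $(F_t-\zeta)/(F_t-\bar\zeta)$ is continuous and nonzero on $\RR\cup\{\infty\}$, and it has finitely many zeros $z_j$, all simple. Apply the Poisson--Jensen formula at $iy$, multiply by $y/2$, and let $y\to\infty$. This gives
\[
\im\zeta=\sum_j\im z_j+\frac1{2\pi}\int_{U_t}\log\Bigl|\frac{F_t(\xi)-\bar\zeta}{F_t(\xi)-\zeta}\Bigr|\,\dd\xi .
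\]
In view of the density of $\mu^{\boxplus t}$, we can rewrite this as
\[
1-n_t(\zeta)=\int K\bigl(\zeta,F_t(\xi)\bigr)\,\mu^{\boxplus t}(\dd\xi),\qquad
K(\zeta,w):=\frac{|w|^2}{2\im\zeta\,\im w}\log\Bigl|\frac{w-\bar\zeta}{w-\zeta}\Bigr| .
\]

Define $P\colon\RR\times\RR^3\to\CC$ by $P(v_0,v'):=v_0+i|v'|$. Then $m$ is the image under $P$ of $\dd v/(2\pi^2|v|^4)$. Integration in spherical coordinates shows that $K(Pv,w)$ is the average of $|u|^2/|v-u|^2$ over the two-dimensional sphere of points $u\in P^{-1}(w)$. By invariance under rotations and dilations of $\RR^4$, it follows that
\begin{equation}\label{eq:oscillation}
\int|n_t(\zeta)-n_t(\zeta/\lambda)|\,m(\dd\zeta)\le C_\lambda:=\int_{\RR^4}\Bigl|\frac1{|v-u_0|^2}-\frac1{|v/\lambda-u_0|^2}\Bigr|\,\frac{\dd v}{2\pi^2|v|^4},
\end{equation}
where $u_0$ is any unit vector. The difference inside the last integral is $O(|v|)$ at $0$ and $O(|v|^{-2})$ at infinity, and its poles are integrable. So $C_\lambda<\infty$. In polar coordinates,
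\[
C_{-1}=\frac2\pi\int_0^\pi\sin^2\theta\int_0^\infty\frac{4|\cos\theta|\,\dd r}{r^4-2r^2\cos2\theta+1}\,\dd\theta=2\int_0^\pi\sin\theta\,|\cos\theta|\,\dd\theta=2 .
\]

Now let $p,q$ be mass families. Summing the identity $(p_k+q_l-1)_+^2=2\int_0^{q_l}(s-1+p_k)_+\,\dd s$ over $k$ and $l$ gives
\[
|p\boxplus q|_2^2=2\int_0^1\bigl|p^{\boxplus1/s}\bigr|_1\cdot s\,\#\{l:q_l>s\}\,\dd s,
\]
and $s\,\#\{l:q_l>s\}\le1$. By Lemma~\ref{lem:atoms}, we deduce that
\[
\Bigl||A_{\lambda_*\mu\boxplus\nu}(\zeta)|_2^2-|A_{\mu\boxplus\nu}(\zeta)|_2^2\Bigr|\le2\int_0^1\bigl|n_{1/s}(\zeta/\lambda)-n_{1/s}(\zeta)\bigr|\,\dd s .
\]
We conclude by \eqref{eq:difference} and \eqref{eq:oscillation}.
\end{proof}

The last ingredient is Voiculescu's computation of the entropy dimension~\cite{V94}, of which we recall a short proof.

\begin{lemma}\label{lem:dimension}
For $\mu\in\PP$ and $\varepsilon>0$, the law $\mu_\varepsilon:=\mu\boxplus\gamma_{\varepsilon^2}$ belongs to $\PP_0$, and $\chi(\mu_\varepsilon)/\log\varepsilon\to1-\delta(\mu)$ as $\varepsilon\downarrow0$.
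\end{lemma}

\begin{proof}
By Lemma~\ref{lem:atoms}, $A_{\mu_\varepsilon}(\zeta)$ is empty for $|\zeta|\le\varepsilon$. So $|G_{\mu_\varepsilon}|\le1/\varepsilon$, and $\mu_\varepsilon$ has a density bounded by $1/(\pi\varepsilon)$. Hence
\[
\chi(\mu_\varepsilon)=\iint\log(|a-b|+\varepsilon)\,\mu_\varepsilon(\dd a)\mu_\varepsilon(\dd b)+O(1).
\]
The quantile functions of $\mu_\varepsilon$ and $\mu$ differ by at most $2\varepsilon$, so replacing $\mu_\varepsilon$ by $\mu$ changes this integral by at most $\log5$. Divide by $\log\varepsilon$ and apply dominated convergence.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:transfer}]
Assume (i) and let $\mu_1,\dots,\mu_n$ be finitely supported. Replacing each $\mu_i$ by $\mu_i\boxplus\gamma_{\varepsilon^2}$ turns $L_j(\bmu)$ into $L_j(\bmu)\boxplus\gamma_{v_j\varepsilon^2}$ for some constant $v_j>0$. Divide the inequality in (i) by $\log(1/\varepsilon)$ and let $\varepsilon\downarrow0$. Lemma~\ref{lem:dimension} and $\sum_jc_j=0$ give (ii).

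Assume (ii), and suppose first that all the coefficients equal $1$. The forms $L_j$ can then be evaluated at $n$-tuples $\mathbf p$ of mass families. By \eqref{eq:dimension}, statement (ii) says that
\begin{equation}\label{eq:pointwise}
\sum_jc_j\,|L_j(\mathbf p)|_2^2\le0
\end{equation}
when the $n$ families are finite and have sum $1$.

This extends to arbitrary mass families. Given $\varepsilon>0$, remove from each family the members not exceeding $\varepsilon$, then add finitely many members not exceeding $\varepsilon$ so that the sum becomes $1$. By \eqref{eq:dominated}, the members of $L_j(\mathbf p)$ that are lost or gained are at most $\varepsilon$. So $|L_j(\mathbf p)|_2^2$ changes by at most $\varepsilon$, and we let $\varepsilon\downarrow0$.

We may thus apply \eqref{eq:pointwise} to $\mathbf p=(A_{\mu_1}(\zeta),\dots,A_{\mu_n}(\zeta))$ for any $\bmu\in\PP_0^n$. By Lemma~\ref{lem:atoms} and \eqref{eq:difference},
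\[
\sum_jc_j\,\chi(L_j(\bmu))=-\int\sum_jc_j\,\bigl|L_j\bigl(A_{\mu_1}(\zeta),\dots,A_{\mu_n}(\zeta)\bigr)\bigr|_2^2\,m(\dd\zeta)\ge0 .
\]
This is (iii), which implies (i).

For general coefficients, let $L_j^0$ be the form obtained from $L_j$ by setting them all equal to $1$. By \eqref{eq:dimension}, the forms $L_j^0$ satisfy (ii), and hence (iii). Removing the coefficients one at a time with Proposition~\ref{pro:dilation}, we see that $\chi(L_j(\bmu))-\chi(L_j^0(\bmu))$ is bounded on $\PP_0^n$. This proves (i).
\end{proof}

\section{Higher-order monotonicity of the free entropy}\label{sec:clt}

We now turn to Theorem~\ref{thm:clt}. Fix $\mu\in\PP_0$. It has no atom, so Lemma~\ref{lem:boundary} applies. For $r>1$, define on $U_r$ the function
\[
W_r:=2\,\im F_r\cdot\frac{F_r'}{F_r},
\]
and let $\|W_r\|\in[0,\infty]$ be its norm in $\mathrm L^2(\mu^{\boxplus r})$. We shall prove \eqref{eq:clt} with
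\[
w_\mu(r):=\frac{\|W_r\|^2-1}{2r}.
\]

The first step is to identify the distribution of the masses of the complex atoms. We foliate $\CC^+$ by the curves $\omega_r(U_r)$. This parametrization is familiar from the study of supports \cite{Biane97,Huang} and of interlacing patterns~\cite{DM}.

\begin{lemma}\label{lem:foliation}
For every measurable $\varphi\colon(0,1)\to[0,\infty)$,
\[
\int\sum_{a\in A_\mu(\zeta)}\varphi(1-a)\,m(\dd\zeta)=\int_1^\infty\varphi(1/r)\,\|W_r\|^2\,\frac{\dd r}{2r}.
\]
\end{lemma}

\begin{proof}
To $z\in\CC^+$ we associate $r:=1+1/g(z)$ and $\xi:=H_r(z)$, which is real. Since $g$ is strictly decreasing along vertical lines, $z+i\varepsilon\in\Omega_r$ for every $\varepsilon>0$. Thus $\omega_r(H_r(z+i\varepsilon))=z+i\varepsilon$, and in the limit $\omega_r(\xi)=z$. In particular, $\xi\in U_r$. Conversely, we saw in the proof of Lemma~\ref{lem:boundary} that every pair $(\xi,r)$ with $r>1$ and $\xi\in U_r$ arises from $z=\omega_r(\xi)$. So $z\mapsto(\xi,r)$ is a smooth bijection onto the set of these pairs.

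Differentiating $\xi=z-(r-1)\eta_\mu(z)$ gives $H_r'(z)\,\dd z=\dd\xi+\eta_\mu(z)\,\dd r$. By \eqref{eq:nonzero}, the bijection is therefore a diffeomorphism, and
\[
|H_r'(z)|^2\,\dd A(z)=\im\eta_\mu(z)\,\dd\xi\,\dd r .
\]
Moreover,
\[
F_r(\xi)=F_\mu(z),\qquad F_r'(\xi)=\frac{F_\mu'(z)}{H_r'(z)},\qquad1-\frac{\im z}{\im F_\mu(z)}=\frac{\im\eta_\mu(z)}{\im F_\mu(z)}=\frac1r .
\]
By \eqref{eq:area}, the left-hand side in the statement equals
\[
\int_1^\infty\varphi(1/r)\,\frac2\pi\int_{U_r}\frac{(\im F_r)^3}{|F_r|^4}\,|F_r'|^2\,\dd\xi\,\frac{\dd r}r .
\]
Given the density of $\mu^{\boxplus r}$, this is the right-hand side.
\end{proof}

The second step is an inequality of isoperimetric type. It comes from the fact that $F_r$ must make a half-turn around the origin.

\begin{lemma}\label{lem:winding}
For every $r>1$ we have $\|W_r\|\ge1$, and equality forces $\mu$ to be semicircular.
\end{lemma}

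\begin{proof}
By Lemma~\ref{lem:boundary}, the function $\theta:=\arg F_r\in[0,\pi]$ is continuous on $\RR$. It equals $\pi$ near $-\infty$ and $0$ near $+\infty$. Let $\beta$ be the first point where $\theta=0$, and let $\alpha$ be the last point before $\beta$ where $\theta=\pi$. Then $(\alpha,\beta)\subseteq U_r$. On this interval, $\im W_r=2\theta'\im F_r$, and the density of $\mu^{\boxplus r}$ is $\sin^2\theta/(\pi\im F_r)$. We may assume that $\|W_r\|<\infty$, and then
\[
\|W_r\|\ge\int|W_r|\,\dd\mu^{\boxplus r}\ge-\int_\alpha^\beta\im W_r\,\dd\mu^{\boxplus r}=-\frac2\pi\int_\alpha^\beta\theta'\sin^2\theta\,\dd\xi=1 .
\]

In case of equality, $W_r=-i$ on $(\alpha,\beta)$. So $|F_r|$ equals a constant $c$ there, and $-2c\,\theta'\sin\theta=1$. Integrating, we get
\[
\xi=b+2c\cos\theta(\xi)=b+F_r(\xi)+c^2/F_r(\xi)
\]
for some real $b$. The identity between the outer terms extends analytically to $\CC^+$. Hence $\mu^{\boxplus r}$ is semicircular, and so is $\mu$.
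\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:clt}]
Let $1\le t<T$ and $\varphi(s):=(1-ts)_+^2-(1-Ts)_+^2\ge0$. By \eqref{eq:difference} and Lemmas~\ref{lem:atoms} and~\ref{lem:foliation},
\[
\chi(\mu^{\boxplus T})-\chi(\mu^{\boxplus t})=\int_1^\infty\varphi(1/r)\,\|W_r\|^2\,\frac{\dd r}{2r}.
\]
Frullani's integral gives $\int_1^\infty\varphi(1/r)\,\frac{\dd r}{2r}=\frac12\log(T/t)$. Subtracting, we obtain
\[
D_\mu(t)-D_\mu(T)=\int_1^\infty\Bigl[\Bigl(1-\frac tr\Bigr)_+^2-\Bigl(1-\frac Tr\Bigr)_+^2\Bigr]w_\mu(r)\,\dd r .
\]
By Lemma~\ref{lem:winding}, $w_\mu\ge0$, with strict inequality everywhere unless $\mu$ is semicircular. Let $T\to\infty$ along the integers. The entropic free central limit theorem~\cite{Wang} states that $D_\mu(T)\to0$, so \eqref{eq:clt} follows by monotone convergence. Differentiating it gives, for $t>1$,
\[
D_\mu'(t)=-2\int_t^\infty\Bigl(1-\frac tr\Bigr)\frac{w_\mu(r)}r\,\dd r,\qquad D_\mu''(t)=2\int_t^\infty\frac{w_\mu(r)}{r^2}\,\dd r .
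\]
This proves the monotonicity statements.

By \eqref{eq:clt}, condition \eqref{eq:criterion} implies $\sum_jc_jD_\mu(t_j)\ge0$. Conversely, let $s\in(0,1)$, and let $\nu\in\PP$ have exactly one atom, of mass $1-s$. By Lemma~\ref{lem:dimension} and \eqref{eq:dimension}, the laws $\nu_\varepsilon=\nu\boxplus\gamma_{\varepsilon^2}\in\PP_0$ satisfy
\[
\frac{D_{\nu_\varepsilon}(t)}{\log(1/\varepsilon)}\longrightarrow1-\delta(\nu^{\boxplus t})=(1-st)_+^2\qquad\text{as }\varepsilon\downarrow0 .
\]
If \eqref{eq:criterion} fails at $s$, it follows that $\sum_jc_jD_{\nu_\varepsilon}(t_j)\to-\infty$.
\end{proof}

\section{Concavity of the free entropy and convexity of the free Fisher information}\label{sec:concavity}

This section is devoted to Corollary~\ref{cor:concavity}. We first note that the free Fisher information can also be read from the complex atoms.

\begin{lemma}\label{lem:fisher}
For every $\mu\in\PP$, we have $\Phi(\mu)=4\int|A_\mu(\zeta)|_1\,|\zeta|^{-2}\,m(\dd\zeta)$.
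\end{lemma}

\begin{proof}
Let $u:=-\im G_\mu$ and $M(y):=\int_\RR u(x+iy)^3\,\dd x$. Since $u$ is harmonic,
\[
M''(y)=6\int_\RR u(x+iy)\,|G_\mu'(x+iy)|^2\,\dd x .
\]
Both $M(y)$ and $yM'(y)$ vanish at infinity, so $M(y)=\int_y^\infty(y'-y)M''(y')\,\dd y'$. As $u/\pi$ is the Poisson integral of $\mu$, letting $y\downarrow0$ gives
\[
\Phi(\mu)=\frac4{3\pi}M(0+)=\frac8\pi\int_{\CC^+}\im z\;u\,|G_\mu'|^2\,\dd A .
\]
Now apply \eqref{eq:area} with $f(z)=\im z/\bigl(|F_\mu(z)|^2\im F_\mu(z)\bigr)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:concavity}]
(i) By Lemma~\ref{lem:atoms}, the masses at $\zeta$ of the law in question are the nonzero numbers among the $(1-\sum_it_i(1-a_i))_+$, with $a_i\in A_{\mu_i}(\zeta)$. These expressions and their squares are convex in $(t_1,\dots,t_n)$. We conclude by \eqref{eq:difference} and Lemma~\ref{lem:fisher}.

(ii) Put $\theta_i:=1/t_i$, and suppose that $\theta_i\le1/2$ for all $i$. Let $p^1,\dots,p^n$ be finite probability vectors, each sorted in non-increasing order. Let $d_i:=1-p^i_1$ and $d:=\sum_id_i$. By Theorem~\ref{thm:transfer}, it is enough to show that
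\[
Q:=|p^1\boxplus\cdots\boxplus p^n|_2^2\le Q':=\sum_i\theta_i(1-d_i/\theta_i)_+^2 .
\]
A member of $p^1\boxplus\cdots\boxplus p^n$ that uses an entry $p^i_k$ with $k\ge2$ is at most $d_i-(d-d_i)$, so it can only occur if $d_i>d/2$. If there is no such index $i$, then $Q=(1-d)_+^2\le Q'$ by Jensen's inequality.

Otherwise there is exactly one such index, say $i=1$. With $b:=d-d_1<d_1$ and $f(x):=(x-b)_+^2$, we have $Q=\sum_kf(p^1_k)$. Jensen's inequality gives $Q'\ge\psi(\theta_1)$, where
\[
\psi(\theta):=\theta\Bigl(1-\frac{d_1}\theta\Bigr)_+^2+(1-\theta)\Bigl(1-\frac b{1-\theta}\Bigr)_+^2 .
\]
For $\theta\le1/2$ we have $\psi'(\theta)=(1-d_1^2/\theta^2)_+-(1-b^2/(1-\theta)^2)_+\le0$. Therefore
\[
Q'\ge\psi(\tfrac12)=2(\tfrac12-d_1)_+^2+2(\tfrac12-b)_+^2 .
\]
The function $f$ is convex and vanishes at $0$. If $d_1\ge1/2$, then $f(p^1_k)\le2p^1_kf(1/2)$ for all $k$, so $Q\le2f(1/2)=\psi(1/2)$. If $d_1<1/2$, then
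\[
Q\le f(1-d_1)+f(d_1)=(1-d_1-b)^2+(d_1-b)^2=\psi(\tfrac12).
\]
In both cases $Q\le Q'$.

Suppose now that $t_1<2$. Take $p^1=(1-d,d)$ with $d>0$ small, and $p^i=(1)$ for $i\ge2$. Then $Q=1-2d+2d^2$, whereas $\sum_i\theta_i|(p^i)^{\boxplus t_i}|_2^2=1-2d+t_1d^2<Q$. By Theorem~\ref{thm:transfer}, the inequality fails.

(iii) The first assertion is Proposition~\ref{pro:dilation} with $\lambda=-1$. For the second, apply (ii) with $t_1=t_2=2$ to the laws of $x$ and $-y$.
\end{proof}

\section{The multidimensional setting}\label{sec:multi}

It remains to prove Proposition~\ref{pro:multi}. Let $X=(X_1,X_2,X_3)$ be a self-adjoint triple in a tracial von Neumann algebra $(M,\tau)$, and let $S$ be a standard free semicircular triple, free from $X$. For $u>0$, set
\[
Y:=X+\sqrt u\,S,\qquad\kappa_X(u):=\sum_{i=1}^3\bigl\|E_{W^*(Y)}(S_i)\bigr\|_2^2\le3 .
\]
By~\cite{V98}, the free Fisher information of $Y$ is $\kappa_X(u)/u$, and $\kappa_X(u)=3+O(1/u)$ as $u\to\infty$. The definition
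\[
\chi^*(X):=\frac12\int_0^\infty\Bigl(\frac3{1+u}-\frac{\kappa_X(u)}u\Bigr)\dd u+\frac32\log(2\pi\mathrm e)
\]
then yields
\begin{equation}\label{eq:kappa}
\chi^*(X+\sqrt\varepsilon\,S)=-\frac12\int_\varepsilon^1\kappa_X(u)\,\frac{\dd u}u+O(1)\qquad\text{as }\varepsilon\downarrow0 .
\end{equation}

Let $y_1,y_2,y_3$ be free standard semicircular elements and let $b_i:=3+y_i\ge1$. For $0<\theta\le1$, take a projection $p$ of trace $\theta$, a triple $(a_i)$ in $pMp$ having the law of $(b_i)$ under the normalized trace, and a standard semicircular element $c$ free from $\{p,a_1,a_2,a_3\}$. Define
\[
X^\theta:=(c\,a_1c,\ c\,a_2c,\ c\,a_3c).
\]
The free cumulants of $X^\theta$ are the moments of $(a_i)$ (see~\cite{NS}), which are $\theta$ times those of $(b_i)$. So for $k\le8$, the sum of $k$ free copies of $X^{1/8}$ has the law of $X^{k/8}$.

\begin{lemma}\label{lem:kappa}
As $u\downarrow0$, we have $\kappa_{X^1}(u)\to0$ and $\liminf\kappa_{X^{1/2}}(u)\ge7/4$.
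\end{lemma}

\begin{proof}
For $\theta=1$ we have $Y_i=3c^2+cy_ic+\sqrt u\,S_i$, where we may take $c$, the $y_i$ and the $S_i$ to be free. Let $e$ be the spectral projection of $|c|$ for $(\varepsilon,\infty)$, and let $d:=c^{-1}e$, which is bounded. Semicircular integration by parts, in $S_i$ on the left and in $y_i$ on the right, gives
\[
\tau\bigl(eS_ie\,f(Y)\bigr)=\sqrt u\;\tau\bigl(dy_id\,f(Y)\bigr)
\]
for every polynomial $f$. Hence $\|E_{W^*(Y)}(S_i)\|_2\le\|S_i-eS_ie\|_2+\sqrt u\,\varepsilon^{-2}$. Let $u\downarrow0$, and then $\varepsilon\downarrow0$.

For $\theta=1/2$, the element $cpc$ is free Poisson with rate $1/2$. Its kernel projection $q$ has trace $1/2$, and $0$ is isolated in its spectrum. View $X$, $S$ and $Y$ as $1\times3$ matrices. We have $qX=0$ and $X_1\ge cpc$. So $0$ is isolated in the spectra of $XX^*$ and $X^*X$, and their kernel projections are respectively $q$ and a projection $\Pi\ge q\otimes I_3$ with $\sum_i\tau(\Pi_{ii})=5/2$.

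Let $q_u$ and $\Pi_u$ be the spectral projections of $YY^*$ and $Y^*Y$ for a small fixed neighborhood of $0$. They are within $O(\sqrt u)$ of $q$ and $\Pi$ in operator norm. Thus $q_uX\Pi_u=(q_u-q)X(\Pi_u-\Pi)=O(u)$, and
\[
u^{-1/2}q_uY\Pi_u\longrightarrow Z:=qS\Pi .
\]
Note that $Z_iq=qS_iq$. The elements $T_i:=Z_i+Z_i^*-Z_iq$ are therefore norm limits, as $u\downarrow0$, of elements of $W^*(Y)$. By freeness,
\[
\sum_i\tau(Z_iS_i)=\sum_i\|Z_i\|_2^2=\tau(q)\sum_i\tau(\Pi_{ii})=\frac54,\qquad\sum_i\|qS_iq\|_2^2=\frac34 .
\]
Since $T_i$ is the orthogonal sum of $Z_i(1-q)$, its adjoint and $qS_iq$, we obtain $\sum_i\tau(T_iS_i)=\sum_i\|T_i\|_2^2=7/4$. The claim follows from the Cauchy--Schwarz inequality.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro:multi}]
Take $x:=X^{1/8}+\sqrt\varepsilon\,S$, so that $s_k$ has the law of $X^{k/8}+\sqrt{k\varepsilon}\,S$ for $k\le8$. Let $\ell:=\frac12\log(1/\varepsilon)$. By \eqref{eq:kappa} and Lemma~\ref{lem:kappa}, as $\varepsilon\downarrow0$,
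\[
\chi^*(s_1)\ge-3\ell+O(1),\qquad\chi^*(s_4)\le-\tfrac74\ell+o(\ell),\qquad\chi^*(s_8)=o(\ell).
\]
Hence $7\chi^*(s_4)-4\chi^*(s_1)-3\chi^*(s_8)\le-\ell/4+o(\ell)$, which is negative for small $\varepsilon$. So $k\mapsto\chi^*(s_k)$ is not concave. Since $\chi^*(s_k)=\chi^*(s_k/\sqrt k)+\frac32\log k$, neither is $k\mapsto\chi^*(s_k/\sqrt k)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ALM}
E. Abbe, J. Li, and M. Madiman, \emph{Entropies of weighted sums in cyclic groups and an application to polar codes}, Entropy \textbf{19} (2017), no.~9, 235.

\bibitem{ABBN}
S. Artstein, K. Ball, F. Barthe, and A. Naor, \emph{Solution of Shannon's problem on the monotonicity of entropy}, J. Amer. Math. Soc. \textbf{17} (2004), 975--982.

\bibitem{BB04}
S. T. Belinschi and H. Bercovici, \emph{Atoms and regularity for measures in a partially defined free convolution semigroup}, Math. Z. \textbf{248} (2004), 665--674.

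\bibitem{BB05}
\bysame, \emph{Partially defined semigroups relative to multiplicative free convolution}, Int. Math. Res. Not. (2005), no.~2, 65--101.

\bibitem{BB07}
\bysame, \emph{A new approach to subordination results in free probability}, J. Anal. Math. \textbf{101} (2007), 357--365.

\bibitem{BV98}
H. Bercovici and D. Voiculescu, \emph{Regularity questions for free convolution}, Oper. Theory Adv. Appl. \textbf{104}, Birkh\"auser, 1998, 37--47.

\bibitem{Biane97}
P. Biane, \emph{On the free convolution with a semi-circular distribution}, Indiana Univ. Math. J. \textbf{46} (1997), 705--718.

\bibitem{Biane98}
\bysame, \emph{Processes with free increments}, Math. Z. \textbf{227} (1998), 143--174.

\bibitem{DY}
B. Dadoun and P. Youssef, \emph{Maximal correlation and monotonicity of free entropy and of Stein discrepancy}, Electron. Commun. Probab. \textbf{26} (2021).

\bibitem{DM}
E. Duse and A. Metcalfe, \emph{Asymptotic geometry of discrete interlaced patterns: Part I}, Internat. J. Math. \textbf{26} (2015), 1550093.

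\bibitem{GSS}
J. Garza-Vargas, N. Srivastava, and Z. Stier, \emph{Finite free information inequalities}, arXiv:2602.15822 (2026).

\bibitem{Huang}
H.-W. Huang, \emph{Supports of measures in a free additive convolution semigroup}, Int. Math. Res. Not. (2015), no.~12, 4269--4292.

\bibitem{KM}
I. Kontoyiannis and M. Madiman, \emph{Sumset and inverse sumset inequalities for differential entropy and mutual information}, IEEE Trans. Inform. Theory \textbf{60} (2014), 4503--4514.

\bibitem{LP}
A. Lapidoth and G. Pete, \emph{On the entropy of the sum and of the difference of independent random variables}, Proc. IEEE 25th Convention of Electrical and Electronics Engineers in Israel, 2008, 623--625.

\bibitem{MW}
A. V. Makkuva and Y. Wu, \emph{Equivalence of additive-combinatorial linear inequalities for Shannon entropy and differential entropy}, IEEE Trans. Inform. Theory \textbf{64} (2018), 3579--3589.

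\bibitem{NS}
A. Nica and R. Speicher, \emph{On the multiplication of free $N$-tuples of noncommutative random variables}, Amer. J. Math. \textbf{118} (1996), 799--837.

\bibitem{Shapiro}
J. H. Shapiro, \emph{The essential norm of a composition operator}, Ann. of Math. \textbf{125} (1987), 375--404.

\bibitem{Shl}
D. Shlyakhtenko, \emph{A free analogue of Shannon's problem on monotonicity of entropy}, Adv. Math. \textbf{208} (2007), 824--833.

\bibitem{ST}
D. Shlyakhtenko and T. Tao, \emph{Fractional free convolution powers}, with an appendix by D. Jekel, Indiana Univ. Math. J. \textbf{71} (2022), 2551--2594.

\bibitem{SV}
S. J. Szarek and D. Voiculescu, \emph{Volumes of restricted Minkowski sums and the free analogue of the entropy power inequality}, Comm. Math. Phys. \textbf{178} (1996), 563--570.

\bibitem{V93}
D. Voiculescu, \emph{The analogues of entropy and of Fisher's information measure in free probability theory, I}, Comm. Math. Phys. \textbf{155} (1993), 71--92.

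\bibitem{V94}
\bysame, \emph{The analogues of entropy and of Fisher's information measure in free probability theory, II}, Invent. Math. \textbf{118} (1994), 411--440.

\bibitem{V98}
\bysame, \emph{The analogues of entropy and of Fisher's information measure in free probability theory, V}, Invent. Math. \textbf{132} (1998), 189--227.

\bibitem{Wang}
J.-C. Wang, \emph{Local limit theorems in free probability theory}, Ann. Probab. \textbf{38} (2010), 1492--1506.

\bibitem{Will}
R. E. Williamson, \emph{Multiply monotone functions and their Laplace transforms}, Duke Math. J. \textbf{23} (1956), 189--207.

\bibitem{Yu}
Y. Yu, \emph{Monotonic convergence in an information-theoretic law of small numbers}, IEEE Trans. Inform. Theory \textbf{55} (2009), 5412--5422.

\end{thebibliography}
\end{document}
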